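# Spherical classes in the homology of $QX$: the conjectures of Eccles and Hưng

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every pointed space $X$, the mod 2 Hurewicz homomorphism of $QX$ vanishes in positive degrees on Adams filtration greater than two. This is the generalized spherical class conjecture. We prove Eccles's conjecture for all suspensions and disprove it in general. We also prove Hưng's conjecture on the Lannes–Zarati homomorphism, for the sphere and for the cohomology of every space.

## 1. Introduction

Coefficients are $\mathbb F=\mathbb F_2$, and $A$ is the Steenrod algebra. Kuhn and McCarty [KM] study the homology of infinite loop spaces through the Goodwillie tower and the derived functors of destabilization. A classical question behind these tools is which homotopy classes this homology detects. For $QX=\Omega^\infty\Sigma^\infty X$, it concerns
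$$h:\pi_d^sX=\pi_dQX\longrightarrow H_dQX,\qquad d>0 .$$
The algebraic counterpart, for an unstable module $M$ with Singer construction $R_sM$, is the Lannes–Zarati homomorphism [LZ]
$$\varphi_s^M:\operatorname{Ext}_A^{s,s+d}(M,\mathbb F)\longrightarrow \operatorname{Hom}_A(R_sM,\Sigma^d\mathbb F).$$
There are four standard conjectures.

* **Curtis** [C]. For $X=S^0$, only classes of Hopf or Kervaire invariant one have $h\ne0$.
* **Eccles** [Z, Conj. 1.2]. For connected $X$ with finitely generated homology, a class with $h\neq0$ is detected by homology or by a primary operation.
* **The generalized spherical class conjecture** (Hưng; [HT], [HP, Conj. 1]). For every $X$, $h$ vanishes on Adams filtration greater than 2.
* **The algebraic conjecture.** $\varphi_s^M=0$ for $s>2$ and $d>0$. This is due to Hưng [H] for $M=\mathbb F$, and is stated for all $M$ in [HT] and [HP, Conj. 2].

**Previous results.** Lannes–Zarati and Kuhn [K3] showed that Adams filtration $s$ forces weight at least $2^s$ in $H_*QX$. For connected $X$ this bounds the filtration of a detected class by $\log_2d$. The algebraic conjecture was known for $M=\mathbb F$ and $s=3,4,5$ (Hưng; Hưng–Quỳnh–Tuấn; see [HP]). Hưng and Powell [HP] proved it, for all $M$, on the image of Singer's transfer. I also recall a 2026 announcement by OpenAI of a proof of Curtis's conjecture, together with Eccles's conjecture for spheres. I have not been able to consult or confirm it. Nothing below depends on it, and I claim no priority for those cases.

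**Theorem A.** *For every pointed CW complex $X$ and every $d>0$, $h$ vanishes on all classes of Adams filtration at least 3.*

**Theorem B.** *Let $X$ have finite type, with $y^2=0$ for all $y\in\tilde H^*X$; for example, let $X$ be a suspension. If $h(\alpha)\neq0$, then $\alpha$ is detected by homology or by a Steenrod square in its mapping cone.*

**Theorem C.** *There is a class $\alpha\in\pi_8^sBSO(3)$ of Adams filtration 2 with $h(\alpha)\ne0$. Thus Eccles's conjecture is false, and Theorem A is sharp even for simply connected spaces.*

**Theorem D.** *Let $M$ be unstable and $d>0$. Then $\varphi_s^M=0$ in each of the following cases:*

1. *$s\ge2$ and $M$ is the suspension of an unstable module;*
2. *$s=3$ and $M=\tilde H^*X$ for a space $X$, in particular $M=\mathbb F$;*
3. *$s\ge4$.*

*There is a four-dimensional unstable module with $\varphi_3^M\neq0$ in stem 8.*

Curtis's conjecture follows as Corollary 4.3.

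The proofs begin by suspending a spherical class until it is a square and examining a mapping cone. This strategy comes from work on Curtis's conjecture; see [C, Z]. I also associate it, together with Dickson algebra calculations, with the announcement mentioned above. The main new step is a degree-halving argument for *relations* in Singer's construction (Proposition 2.3). It is an analogue for $\operatorname{Tor}_1$ of the squaring operation of Kameko and Hưng. Milnor operations and the universal examples $F(n)$ are used in a related way in [HP].

## 2. Relations in the Singer construction

### 2.1. Notation

All modules are bounded below. Let $q_0=Sq^1,q_1,\dots$ be the Milnor primitives, and let $E$ be the exterior algebra they generate. Write $\Phi$ for the doubling functor, so that $A/A\bar E=\Phi A$. Put $Sq_iy=Sq^{|y|-i}y$ and $y^2=Sq_0y$. For unstable $M$, squaring is an $A$-map $\Phi M\to M$, so $\bar Ey^2=0$.

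Write $[\theta|u]$ for $\theta\otimes u\in\bar A\otimes_AN$, and put
$$T(N)=\operatorname{Tor}_1^A(\mathbb F,N)=\ker(\bar A\otimes_AN\to N).$$
An extension $0\to\Sigma^j\mathbb F\to\tilde N\to N\to0$ defines a functional $c$ on $T(N)^j$, by $c(\sum[\theta_i|u_i])=\sum\theta_i\tilde u_i$. If $G$ is free on $v$, change of rings shows that
$$T(\Phi G)\text{ has basis }[q_i|\Phi v],\quad i\ge0.\tag{1}$$

For any module $M$, Singer's construction [S] is $RM=\mathbb F[x]\otimes\Phi M$. It is spanned by elements $x^aSt\,y$ of degree $a+2|y|$, with
$$Sq(x^aSt\,y)=\sum_l x^a(1+x)^{a+|y|-l}St(Sq^ly).\tag{2}$$
We will also use
$$q_i(x^aSt\,y)=(a+|y|)\,x^{a+2^{i+1}-1}St\,y+\sum_{l<i}x^{a+1+2^{i+1}-2^{l+2}}St(q_ly).\tag{3}$$
For unstable $M$ we have $St\,y=\sum x^iSq_iy\in\mathbb F[x]\otimes M$, which is multiplicative in $y$. So (3) follows for products of one-dimensional classes $t$ from $St\,t=t^2+xt$. Formulas of this kind then hold for all $M$. Indeed, in a given range, $A$ acts faithfully on a long such product, and (2) depends only on $|y|$ modulo a power of 2.

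Put $R^+M=xRM\cong\Sigma^{-1}R\Sigma M$, so that $RM/R^+M=\Phi M$.

Let $F(n)=\Sigma^nA/B(n)$ be the free unstable module, with generator $\iota$. The left ideal $B(n)$ is spanned by the Milnor basis elements of excess $>n$. It is generated by the $Sq^l$ with $l>n$. To see this, note that $x^aSt\,y\mapsto Sq^{a+|y|+1}y$ is $A$-linear by the Adem relations. It maps $R\Sigma^nA$, which is generated by the $x^aSt\,\iota$, onto $B(n)$.

### 2.2. Halving degrees

Define $\Psi N$ by $\Sigma\Phi\Psi N=(N/\bar EN)^{\rm odd}$. The five-term exact sequence for $E\subset A$ gives a surjection
$$\Psi:T(N)^{2j+1}\to T(\Psi N)^j ,$$
which sends $[Sq^{2i}|u]$ to $[Sq^i|\bar u]$. It is bijective if $\operatorname{Tor}_1^E(\mathbb F,N)^{\rm odd}=0$.

Put $K(M)=M^{\rm odd}+\bar EM$, and define $M'$ by $\Phi M'=M/K(M)$. Write $y'\in M'$ for the class of $y$. Then $F(2n)'=F(n)$, and $M'=0$ if $M$ is generated in odd degrees.

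Call $M$ *good* if $\operatorname{Tor}_1^E(\mathbb F,M)^{\rm even}=0$. Free modules are good. So is a module presented by relations of odd degree, since its module $J$ of relations has $J/\bar EJ$ concentrated in odd degrees.

The module $F(n)$ is also good. Milnor's formula
$$q_iSq(r_1,\dots)=(r_{i+1}+1)Sq(\dots,r_{i+1}+1,\dots)$$
splits it over $E$ into modules $E/\bar E^k$ with $k\equiv n+1$, on generators of degree $\equiv n \pmod 2$. For each of these, $\operatorname{Tor}_1^E=\bar E^k/\bar E^{k+1}$ lies in odd total degree.

**Lemma 2.1.**

(a) *$\Psi RM=RM'$ and $\Psi R^+M=RM'\times_{\Phi M'}M$. Here $xSt\,y\mapsto(St\,y',y)$, and $x^{2a+1}St\,y\mapsto(x^aSt\,y',0)$ for $a>0$. In particular, $R^+M'$ and $K(M)$ are submodules of $\Psi R^+M$.*

(b) *If $M$ is good, then $\operatorname{Tor}_1^E(\mathbb F,R^+M)^{\rm odd}=0$. Hence $\Psi$ is injective on $T(R^+M)^{\rm odd}$.*

*Proof.* (a) Apply (3) with $a$ even, and induct on $i$. This shows that the odd part of $\bar ER^+M$ is spanned by the $x^aSt\,y$ with $a\ge3$ odd and $y\in K(M)$. For $RM$ the same holds with $a\ge1$. The stated maps are $A$-linear by (2).

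(b) Let $\sum[q_i|u_i]\in\bar E\otimes_ER^+M$ be a cycle of odd degree. Each $u_i$ is a sum of terms $x^aSt\,y$ with $a\ge2$ even. If $|y|$ is even, then $x^aSt\,y=q_0(x^{a-1}St\,y)$, so the term can be absorbed into $[q_0|u_0]$. We may therefore assume that only odd $|y|$ occur in the $u_i$ with $i\ge1$.

Let $a$ be the least exponent occurring in these $u_i$, and write $u_{l+1}=x^aSt\,y_l+\cdots$. In the equation $\sum q_iu_i=0$, consider the terms $x^{a+1}St\,y$ with $|y|$ even. They give $\sum q_ly_l=0$. Since $M$ is good, $y_l=\sum_kq_ky_{lk}$ with $y_{lk}=y_{kl}$. Add the zero element
$$\sum_{l,k}[q_{l+1}|q_{k+1}(x^{a-1}St\,y_{lk})]$$
and absorb terms as before. By (3), this increases $a$.

The process terminates with $[q_0|u_0]$, where $q_0u_0=0$. By (3), only even $|y|$ then occur in $u_0$. Thus $u_0\in q_0R^+M$, and the cycle is zero. ∎

**Lemma 2.2.** *Let $\psi:RM\to\Sigma^m\mathbb F$ be $A$-linear, with $2^r\mid m+1$. If $\psi(x^aSt\,y)\ne0$, then $2^r$ divides $a+1$ and $|y|$.*

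*Proof.* If $r\ge1$, then $a$ is odd and $\psi$ descends to an $A$-map $RM'\to\Sigma^{(m-1)/2}\mathbb F$. So $|y|$ is even, and induction applies to $x^{(a-1)/2}St\,y'$. ∎

### 2.3. The key vanishing result

For $M$ unstable, $y\in M^n$ and $a\ge1$, instability gives a cycle
$$\kappa(a,y)=[Sq^{a+2n+1}\,|\,x^aSt\,y]\in T(R^+M).$$

**Proposition 2.3.** *Write $a+1=2^rb$ with $b$ odd, and suppose $2^r\mid n$. Then $\kappa(a,y)=0$ if $b\ge3$, and also if $b=1$ and $y^2\in q_{r-1}M$.*

*Proof.* Suppose $b\ge3$. We may take $y=\iota\in F(n)$. If $r=0$, then
$$\kappa=[Sq^1|x^{2a}St\,\iota^2]=[Sq^1|Sq^1(x^{2a-1}St\,\iota^2)]=0.$$
If $r>0$, then $\Psi\kappa(a,\iota)$ is the image of $\kappa((a-1)/2,\iota')$. Induction and Lemma 2.1(b) give $\kappa=0$.

Now let $b=1$, so that $r\ge1$.

*Step 1: a universal source.* Let $G$ be free on $v$ of degree $2n$. Since $St\,v$ generates $RG/R^+G\cong A/A\bar E$, we have
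$$\bar RG:=RG/A\,St\,v=R^+G/A\bar E\,St\,v .$$
If $w\in L^{2n}$ and $\bar Ew=0$, then $\bar E\,St\,w=0$ by (3). So $v\mapsto w$ induces a map $\pi_w:\bar RG\to R^+L$.

We have $q_0St\,v=0$, and the image of $q_{i+1}St\,v$ in $\Psi R^+G$ is $(0,q_iv)$. These images generate $K(G)$. Hence $\Psi\bar RG=RG'$. The map $\Psi\pi_w$ sends $St\,v'$ to $(St\,w',w)$, and on $R^+G'$ it is induced by $v'\mapsto w'$.

*Step 2: there is $\zeta\in T(\bar RG)$ with $\pi_{\iota^2}\zeta=\kappa(2^r-1,\iota)$ in $T(R^+F(n))$.* By Lemma 2.1(b), this can be checked after applying $\Psi$. The module $N=\Psi R^+F(n)$ is unstable. Put $u=(St\,\iota',\iota)\in N^n$, so that $\Psi\pi_{\iota^2}(St\,v')=u^2$.

For $r=1$, choose $\zeta$ with $\Psi\zeta=[Sq^1|St\,v']$, which is a cycle because $n$ is even. Its image is $[Sq^1|u^2]=[Sq^{n+1}|u]=\Psi\kappa(1,\iota)$.

For $r\ge2$, induction gives $\zeta'\in T(\bar RG')$, of degree $2n+2^r-1$, with $\pi_{\iota'^2}\zeta'=\kappa(2^{r-1}-1,\iota')$. It lifts to $\tilde\zeta\in T(RG')$, because $A\,St\,v'$ is generated in degree $2n$. Choose $\zeta$ with $\Psi\zeta=\tilde\zeta$. The map $\Psi\pi_{\iota^2}$ is the sum of
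$$RG'\to\bar RG'\xrightarrow{\pi_{\iota'^2}}R^+F(n/2)\subset N
\qquad\text{and}\qquad
RG'\to\Phi G'\xrightarrow{\Phi v'\mapsto\iota^2}F(n)\xrightarrow{\iota\mapsto u}N,$$
as one checks on $R^+G'$ and on $St\,v'$.

The first map sends $\tilde\zeta$ to $\Psi\kappa(2^r-1,\iota)$. The second kills it, because $T(F(n))^{2n+2^r-1}=0$. Indeed, the only possible generator of $B(n)$ in the relevant degree is $Sq^{n+2^r-1}=Sq^1Sq^{n+2^r-2}$, and this lies in $\bar AB(n)$.

*Step 3.* Suppose $y^2=q_{r-1}y_1$. Let $L=Av_1/A\bar Eq_{r-1}v_1$, where $|v_1|=|y_1|$ is odd, and put $w=q_{r-1}v_1$. The map $L\to M$ with $v_1\mapsto y_1$ carries $\pi_w\zeta$ to $\pi_{y^2}\zeta=\kappa(2^r-1,y)$.

The module $L$ is good, and $L'=0$. So $\Psi\pi_w:RG'\to L$ factors through $\Phi G'$. By (1), $\Psi(\pi_w\zeta)$ is a multiple of $[q_{r-1}|q_{r-1}v_1]=0$. Thus $\pi_w\zeta=0$. ∎

### 2.4. Higher Singer functors

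Let $\mathbb F[\Delta_0,\dots,\Delta_{n-1}]$ be the Dickson algebra, with $|\Delta_i|=2^n-2^i$. Put $\Delta_n=1$ and $e=e_n=\Delta_0$. For unstable $M$, the submodule $R_nM\subset\mathbb F[x_1,\dots,x_n]\otimes M$ is the free module over the Dickson algebra on the iterated powers $St_ny$ of a basis of $M$. We have $R_nM\subset R(R_{n-1}M)$, $e_n=xSt(e_{n-1})$, and $eR_nM=\Sigma^{-1}R_n\Sigma M$. Reduction modulo $x$ gives an exact sequence [LZ]
$$0\to eR_nM\to R_nM\xrightarrow{\rho}\Phi R_{n-1}M\to0.\tag{4}$$

The stabilizer of $x$ in $GL_n(\mathbb F)$ has odd index. Summing over its cosets gives a retraction $\tau:R(R_{n-1}M)\to R_nM$, linear over $A$ and over the Dickson algebra. Moreover $\rho\tau(St\,y)=\Phi y$: the cosets correspond to nonzero linear forms, and modulo $x$ the terms for $\ell$ and $\ell+x$ cancel.

For $n,r\ge1$ we have
$$y\in e^{2^r-1}R_nM\ \Longrightarrow\ y^2\in q_{r-1}(eR_nM).\tag{5}$$
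Indeed, write $e=xg$ and $k=2^r-1$. Then $e^{2k}=q_{r-1}\tau(x^kg^{2k})$, the element $\tau(x^kg^{2k})$ is divisible by $e$, and $q_{r-1}$ kills squares.

**Theorem 2.4.** *Let $M$ be unstable, $n\ge1$, and let $\psi:R_nM\to\Sigma^m\mathbb F$ be $A$-linear. Suppose that a functional $c$ on $T(eR_nM)$ satisfies $c[Sq^{m+1}|u]=\psi(u)$ for all $u\in(eR_nM)^m$. If $n\ge2$, or if all squares in $M$ vanish, then $\psi(eR_nM)=0$.*

*Proof.* Otherwise let $a\ge1$ be maximal with $\psi(e^aR_nM)\ne0$. The elements $e^a\tau(St\,y_1)$ span $e^aR_nM$ modulo $e^{a+1}R_nM$. Hence $\psi\tau(x^aSt\,y)=1$ for some $y=e_{n-1}^ay_1$.

Let $2^r$ exactly divide $m+1=a+1+2|y|$. By Lemma 2.2, $2^r$ divides $|y|$ and exactly divides $a+1$. Put $L=e_{n-1}R_{n-1}M$. Then $\tau(R^+L)\subset eR_nM$ and $c(\tau\kappa(a,y))=1$, so $\kappa(a,y)\neq0$ in $T(R^+L)$. Proposition 2.3 forces $a=2^r-1$ and $y^2\notin q_{r-1}L$. For $n\ge2$ this contradicts (5). For $n=1$ it contradicts $y^2=0$. ∎

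One more relation is needed for spaces with nonzero squares.

**Lemma 2.5.** *Let $M$ be unstable and $p\ge2$. Let $b\in M$ satisfy $|b|\equiv1\pmod4$ and $Sq^1b\in Sq^3Sq^1M$. Put*
$$u=e^3St_pb+e\Delta_1St_p(Sq^1b).$$
*Then $[Sq^4|u]$ vanishes in $\bar A\otimes_AeR_pM$ if $p\ge3$, and in $\bar A\otimes_AR_2M$ if $p=2$.*

*Proof.* Put $B=St_pb$, $B_1=St_pSq^1b$ and $w=\sum_{i\le p}\Delta_i$. For $|t|=1$, the class $f=St_pt=\sum\Delta_it^{2^i}$ satisfies $Sq\,f=f(f+w)$. This gives
$$Sq\,\Delta_i=w\sum_{j\le i}\Delta_j+\sum_{j<i}\Delta_j^2,\qquad Sq(St_py)=\sum_lw^{|y|-l}St_p(Sq^ly).\tag{6}$$

*The case $p\ge3$.* Put $U=e\Delta_2^2B+e\Delta_3B_1$. By (6),
$$\sum_{i\le8}Sq^iU=e(\Delta_2^2+\Delta_1^2+e^2)B+e(\Delta_3+\Delta_2+\Delta_1+e)B_1.$$
(For $p=3$, each summand of $U$ contributes a further term $e\Delta_2^2B_1$, and these cancel.) Thus $Sq^6U=u$ and $Sq^1U=Sq^2U=Sq^8U=0$. Now use $Sq^4Sq^6=Sq^2Sq^8+Sq^9Sq^1+Sq^8Sq^2$.

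*The case $p=2$.* By additivity we may assume that $Sq^1b=0$ or that $b=Sq^2Sq^1v$.

If $Sq^1b=0$, put $U=e^2\Delta_1B$. Then $Sq^1U=u$, $Sq^3U=0$ and $Sq^4U=e^4B=Sq^1(e^3\Delta_1B)$. Use $Sq^4Sq^1=Sq^2Sq^3+Sq^1Sq^4$.

If $b=Sq^2Sq^1v$, work in the free module $G$ on $v$, whose degree is even. Formula (6) gives $Sq^4u=0$. Because of the retraction $\tau$, it suffices to prove that $[Sq^4|u]=0$ in $T(R^+RG)$. Apply Lemma 2.1 to $RG=\Sigma R^+\Sigma^{-1}G$. It shows that $RG$ is good and that $K(RG)=R^+G$.

Let $x_1$ be the inner variable and put $b_1=Sq^1b$. Then $e=xSt\,x_1$ and $\Delta_1=x^2+St\,x_1$, so
$$u=x\,St(x_1^2St\,b_1)+x^3St(x_1St\,b_1+x_1^3St\,b).$$
Therefore $\Psi[Sq^4|u]$ is the image of $[Sq^2|x_1^2St\,b_1]\in T(R^+G)$. After one suspension, this class lies in $T(R\Sigma G)$ in degree $2(|v|+1)+11$.

That group is zero. On one side, $T(R^+\Sigma G)^{\rm odd}\cong T(\Sigma G)=0$ by Lemma 2.1. On the other, $T(\Phi\Sigma G)$ vanishes in this degree by (1). Since $RG$ is good, $[Sq^4|u]=0$. ∎

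## 3. Leading terms of spherical classes

In this section $X$ has finite type and $M=\tilde H^*X$. Let $P_NZ$ be the Goodwillie tower of $\Sigma^\infty\Omega^\infty Z$, with layers $D_iZ=(Z^{\wedge i})_{h\Sigma_i}$. Write $y^{[i]}\in H^*D_iX$ for the external power of $y$. We use the following known facts.

**(F1)** [K1, K2] The tower of $\Sigma^\infty X$ splits naturally, and the components are the James–Hopf maps $j_i:\Sigma^\infty QX\to\Sigma^\infty D_iX$. They embed $H_*QX$ in $\prod_i\tilde H_*D_iX$, respecting products and Dyer–Lashof operations. For connected $X$ the image is the direct sum. We call $i$ the *weight*.

**(F2)** [AK], [KM, §§1.2–1.3, 4.4, 5.2] For every spectrum $Z$, the homology spectral sequence of the tower is one of Hopf algebras. Its coproduct is induced by the diagonal, and on $E^1$ by transfers. On every page, the primitives are represented by elements of the spaces $\mathcal R_n\subset H_*D_{2^n}Z$ spanned by Dyer–Lashof operations of length $n$. The maps $\epsilon:\Sigma P_NZ\to P_N\Sigma Z$ are compatible with homology suspension. The kernel of $\epsilon_*$ on $\mathcal R_n$ consists of the squares of elements of $\mathcal R_{n-1}$.

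**(F3)** [LZ], [KM, §§2.3, 4] For $Z=\Sigma^\infty X$, the space $\mathcal R_n$ is the image of the diagonal $BV_{n+}\wedge X\to D_{2^n}X$, where $V_n=(\mathbb Z/2)^n$. It is dual to $R_nM$, and squaring is dual to $\rho$. The image of $\epsilon^*$ is a copy of $eR_nM$ inside $H^*D_{2^n}X$.

If $h(\alpha)\ne0$, call its nonzero component of least weight the *leading term*. Spherical classes are primitive and annihilated by $\bar A$, so the leading term is an annihilated element of some $\mathcal R_s$. Under suspension it remains the leading term until it dies. If $s\geq1$ it does die, for connectivity reasons, and its last nonzero suspension is the square of an annihilated class.

We also need the following:
$$\text{for }z\in\mathcal R_p,\text{ the transfer }D_{k2^p}X\to D_kD_{2^p}X\text{ sends }z^k\text{ to }z^k.\tag{7}$$
The class $z^k$ is carried by $V_p^k$. The only partition into blocks of size $2^p$ fixed by this group is its orbit partition. The other terms of the double coset formula therefore involve transfers to proper subgroups of $V_p^k$, and these vanish.

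**Lemma 3.1.** *Suppose the leading term of $h(\alpha)$ is $z^2$, with $z\in\mathcal R_n$ of degree $m$, and put $W=2^n$. Then $\beta=j_W\alpha$ is zero in homology. The functional of its mapping cone satisfies*
$$c[Sq^{m+1}|u]=\langle u,z\rangle\qquad\text{for all }u\in H^mD_WX.$$

*Proof.* The first claim holds because $W<2W$. The group $\pi_{2m}^sK(\mathbb F,m)=\mathbb Z/2$ is generated by a framed $S^m\times S^m$ and is detected by the functional $Sq^{m+1}$ [B]. It is also detected by $\langle\iota^{[2]},j_2(-)\rangle$, since this invariant is a quadratic refinement of the cup product. By naturality,
$$c[Sq^{m+1}|u]=\langle u^{[2]},j_2\beta\rangle.$$

Let $\hat j_W:QX\to QD_WX$ be adjoint to $j_W$. The natural transformation $j_2\hat j_W$ has a $2W$-excisive target, so it equals $\sum_{i\le2W}f_ij_i$ for natural maps $f_i$. In the configuration model [K1], $\hat j_W$ sends a configuration to the configuration of its $W$-element subsets. Thus $f_i$ collects the unordered pairs of such subsets whose union has $i$ elements. In particular, $f_{2W}$ is the transfer.

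The classes $j_i\alpha$ with $i<2W$ vanish in homology. So (7) gives $\langle u^{[2]},j_2\beta\rangle=\langle u^{[2]},z^2\rangle=\langle u,z\rangle$. ∎

**Proposition 3.2.** *Suppose the leading term of $h(\alpha)$ has weight $2^s$.*

(a) *If all squares in $M$ vanish, then $s\le1$.*

(b) *If $s\ge3$, the leading term is the $2^s$-th power of an even-dimensional class of $\tilde H_*X$.*

*Proof.* Assume that $s\ge3$, or that $s=2$ and squares vanish. Replace $X$ by the suspension $\Sigma^kX$ in which the leading term is $z^2$, with $z\in\mathcal R_{s-1}$ of degree $m$. By Lemma 3.1 and Theorem 2.4, $z$ vanishes on $eR_{s-1}M$. So $z$ is a square.

Write $z=z_1^{2^l}$ with $l\ge1$ and $z_1\in\mathcal R_p$, where $p=0$ or $z_1$ is not a square. Choose $y\in e_pR_pM\subset H^*D_{2^p}X$ with $\langle y,z_1\rangle=1$. Compose $j_{2^{s-1}}\alpha$ with the transfer to $D_{2^l}D_{2^p}X$. Since $m$ is even, Lemma 3.1 and (7) show that the mapping cone of this composite satisfies
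$$c\,[Sq^1|(y^2)^{[2^l]}]=c\,[Sq^{m+1}|y^{[2^l]}]=1.$$

Suppose $y^2\in\operatorname{im}Sq^1$. Then $y^2$ is the reduction of an even-dimensional integral torsion class, and hence so is its external power. A torsion class vanishes on $S^{2m}$, so it extends integrally over the mapping cone. Then $Sq^1$ kills the extension, contradicting the display.

Thus $y^2\notin\operatorname{im}Sq^1$. By (5) with $r=1$, we have $p=0$. Since $y^2\ne0$, we get $k=0$ and assertion (a). Finally $|y|$ is even, since otherwise $y^2=Sq^1Sq^{|y|-1}y$. ∎

**Proof of Theorem B.** By Proposition 3.2, $s\le1$. If $s=0$, then $\alpha$ is nonzero in homology. If $s=1$, suspend until the leading term is a square and apply Lemma 3.1 with $W=1$. ∎

## 4. Proof of Theorem A

**Lemma 4.1.** *Let $Z$ be a spectrum and $j\ge0$. If $\gamma\in\pi_jZ$ has Adams filtration at least 3, then its image under $\pi_j\Omega^\infty Z\to\pi_jP_2Z$ has filtration at least 2.*

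*Proof.* The spectrum $P_2Z$ is the fibre of a natural arrow $\delta_Z:Z\to\Sigma D_2Z$. Work in the stable $\infty$-category of arrows of spectra. Call a map of arrows a *ghost* if both components vanish in homology. Call an arrow *injective* if it is a sum of arrows $K\to0$ and $K=K$, with each $K$ an $H\mathbb F$-module. A ghost followed by a map to an injective arrow is null.

Write $\gamma$ as a composite of three maps that vanish in homology. Then $\delta_{S^j}\to\delta_Z$ is a composite of three ghosts.

Let $I$ be the fibre of $S\to H\mathbb F$. Then $U=S/I^{\wedge2}$ is the fibre of a map of spectra between two $H\mathbb F$-modules. Also, any arrow $Z\to B$ is the fibre of $(Z\to0)\oplus(B=B)\to(B\to0)$. Hence $U\wedge\delta_Z$ is the total fibre of a square of injective arrows, and so has a filtration with three injective layers.

It follows that $\delta_{S^j}\to U\wedge\delta_Z$ is null. Taking fibres, $P_2S^j\to U\wedge P_2Z$ is null. The image of $\gamma$ factors through $P_2S^j$, which proves the lemma. ∎

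Suppose that $\alpha\in\pi_d^sX$ has filtration at least 3 and that $h(\alpha)\ne0$. By compactness, assume $X$ is finite. Both $h$ and the filtration depend only on $\Sigma^\infty X$. Splitting this spectrum, we may assume that $X$ is connected or is $S^0$.

Let the leading term have weight $2^s$. By Lemma 4.1, $j_1\alpha$ and $j_2\alpha$ have filtration at least 2, and the same holds for every suspension of $\alpha$. So $s\neq0$, and Lemma 3.1 excludes $s=1,2$. By Proposition 3.2, the leading term is $z^{2W}$, where $W=2^{s-1}\ge4$ and $z\in H_nX$ with $n>0$ even. In particular, $X$ is connected.

Put $H=\tilde H^*QX$. Let $H_{\le N}=H^*P_N\Sigma^\infty X$ be its part of weight at most $N$, and put
$$J_N=\sum_{a+b\le N}H_{\le a}H_{\le b}\subset H_{\le N},\qquad \bar H=H_{\le W}/(J_W+H_{\le2}).$$
By (F2), $H_{\le4}/(J_4+H_{\le2})=R_2M$. By (F1) and (F3), the primitives of $H$ form $\bigoplus_pe_pR_pM$. The components of a primitive are its restrictions along the maps $g_p:BV_p\times X\to QX$.

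Choose $y\in H^nX$ with $\langle y,z\rangle=1$. Put $\gamma_i=j_i^*y^{[i]}$ and $m=Wn$. The image $\beta_W$ of $\alpha$ in $\pi_dP_W\Sigma^\infty X$ is zero in homology, so it defines an extension of $H_{\le W}$. By Lemma 3.1, its functional satisfies
$$c[Sq^{m+1}|\gamma_W]=1.\tag{8}$$

**Lemma 4.2.** *This extension is pulled back from $\bar H$.*

*Proof.* Put $Z=\Sigma^{-1}\Sigma^\infty X$. For each $N$, the image of $\alpha$ in $P_N\Sigma^\infty X$ factors as $\epsilon\beta'_N$, where $\beta_N':S^d\to\Sigma P_NZ$.

First, $\beta_W'$ is zero in homology. Otherwise its leading term, in some weight $i\le W$, would be a primitive of odd degree $d-1$ in the spectral sequence for $Z$. By (F2) it would be represented by an element of some $\mathcal R_p$. This element is not a square, so it has nonzero suspension. Then $h(\alpha)$ would have a nonzero component of weight $i$, which is false.

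Second, $\epsilon^*J_N=0$. For $a+b\le N$, the reduced diagonal followed by projection to $P_a\wedge P_b$ factors naturally through $P_N$, because the target is $N$-excisive. Its composite with $\epsilon$ is null by the same universal property, since the reduced diagonal of a suspension is naturally null.

So the extension is pulled back from one of $H_{\le W}/J_W$. Its pullback to $H_{\le2}/J_2$ is induced by $\beta_2'$, and this splits by Lemma 4.1.

In odd degrees $H_{\le2}/J_2$ is spanned by primitives, because $(RM)^{\rm odd}\subset R^+M$. A nonzero primitive of odd degree is indecomposable, by Milnor–Moore. Hence $H_{\le2}/J_2\to H_{\le W}/J_W$ is injective in degree $d+1$. The splitting therefore descends to the image of this map, and we can divide by it. ∎

We contradict (8) by showing that $[Sq^{m+1}|\gamma_W]=0$ in $T(\bar H)$.

The series $\Gamma=1+\sum_{i>0}\gamma_i\nu^i$ is grouplike, and $g_p^*\Gamma=1+\nu^{2^p}St_py$. In every series below, the coefficient of $\nu^i$ has weight at most $i$. A product of two such series without constant terms has its $\nu^W$-coefficient in $J_W$.

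*The operations $Sq^1$ and $Sq^2$ kill $\gamma_W$ in $\bar H$.* Modulo $\lambda^3$, the series
$$(\Gamma+\lambda Sq^1\Gamma+\lambda^2Sq^2\Gamma)/\Gamma$$
is grouplike, so it defines a ring homomorphism on $H_*QX$. Since $n$ is even, (6) shows that its values on $\mathcal R_p$ are divisible by $\lambda^{2^p}$. It therefore kills all monomials of weight at least 3, so its nonconstant coefficients lie in $H_{\le2}$. Modulo $J_W$, the coefficient of $\lambda^i\nu^W$ is $Sq^i\gamma_W$ for $i=1,2$. This proves the claim.

Since $8\mid m$, we have $Sq^{m+1}=Sq^4Sq^{m-3}+Sq^mSq^1+Sq^{m-1}Sq^2$. Therefore
$$[Sq^{m+1}|\gamma_W]=[Sq^4|Sq_3\gamma_W]\quad\text{in }\bar A\otimes_A\bar H.\tag{9}$$

*Computation of $Sq_3\gamma_W$.* The series $St\,\Gamma=\sum x^iSq_i\Gamma$ is grouplike. So $(\partial_xSt\,\Gamma)/St\,\Gamma$ is primitive, and its coefficient of $x^2\nu^W$ is congruent to $Sq_3\gamma_W$ modulo $J_W$.

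Fix $p\ge2$ with $\mu=W/2^p\ge1$. Put $y_i=Sq_iy$ and $S=\sum x^iy_i$, and write $S^{\mu-1}\partial_xS=\sum x^ib_i$. We have
$$St\,St_py=\sum_i f^iSt_py_i,\qquad f=St_px=ex+\Delta_1x^2+\cdots,\qquad\partial_xf=e.$$
So the component of our primitive in $eR_pM$ is the coefficient of $x^2$ in $e\sum f^iSt_pb_i$, namely
$$u_p=e^3St_pb_2+e\Delta_1St_pb_1 .$$
Thus $Sq_3\gamma_W=\sum_{p\ge2}u_p$ in $\bar H$.

We check the hypotheses of Lemma 2.5 for $b=b_2$. Its degree is $2\mu n-3\equiv1\pmod4$. If $\mu=1$, then $b_1=0$ and $b_2=y_3$ is killed by $Sq^1$. If $\mu\ge2$, then
$$b_1=y_0^{\mu-2}y_1^2,\qquad b_2=y_0^{\mu-1}y_3+y_0^{\mu-2}y_1y_2+\tbinom{\mu-1}2y_0^{\mu-3}y_1^3 .$$
Since $Sq^1y_2=y_1$ and $Sq^1$ kills $y_0,y_1,y_3$, we get $Sq^1b_2=b_1$. Put $v=y^{\mu-2}y_2$, of degree $4k+2$. Then
$$b_1=(Sq^1v)^2=Sq^{4k+3}Sq^1v=Sq^3Sq^1Sq^{4k}v.$$

Now apply Lemma 2.5, using the maps $R_2M\to\bar H$ and $eR_pM\to\bar H$ for $p\ge3$. Every $[Sq^4|u_p]$ vanishes. So (9) is zero, contradicting (8) and Lemma 4.2. This proves Theorem A. ∎

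**Corollary 4.3 (Curtis's conjecture).** *If $\alpha\in\pi_d^s(S^0)$, $d>0$ and $h(\alpha)\ne0$, then $\alpha$ has Hopf or Kervaire invariant one.*

*Proof.* By Proposition 3.2(b), $s=1$ or $2$. If $s=1$, Lemma 3.1 gives Hopf invariant one. If $s=2$, Proposition 3.2(a) for $S^1$ shows that the leading term is already a square $z^2$. Here $z\in H_m\mathbb{RP}^\infty$ is annihilated, so $m=2^i-1$. By Theorem A, $\alpha$ has filtration at most 2. In stem $2^{i+1}-2$ it must therefore be detected by $h_i^2$, and Browder's theorem [Br] applies. ∎

## 5. Proof of Theorem C

Let $M=\tilde H^*BSO(3)\subset\mathbb F[w_2,w_3]$.

*The bar cycle $\omega=[Sq^1|Sq^1|w_2^4]$ is nonzero in $\operatorname{Tor}_2^A(\mathbb F,M)$.* The class $w_2$ generates a copy of $F(2)$. We have $w_2^4=Sq^4Sq^2w_2$ and $Sq^1Sq^4Sq^2=Sq^4Sq^3$. So $\omega$ comes from
$$[Sq^5|Sq^3]\in T(B(2))\cong\operatorname{Tor}_2^A(\mathbb F,F(2)).$$

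The elements $Sq^3$ and $Sq^4$ define a map $\Sigma^3A/ASq^1\oplus\Sigma^4A\to B(2)$. It is onto through degree 7, because $Sq^5=Sq^1Sq^4$, $Sq^6=Sq^2Sq^4+Sq^3Sq^3$ and $Sq^7=Sq^3Sq^4$. Both sides have dimensions $1,1,2,2,3$ in degrees $3,\dots,7$, so it is bijective there. Since $Sq^5\neq0$ in $A/ASq^1$, the relation $Sq^5\cdot Sq^3=0$ in degree 8 is indecomposable. Thus $[Sq^5|Sq^3]\ne0$.

Through degree 8, $M/F(2)$ has basis $w_2^3$, $Sq^1w_2^3$, $Sq^2w_2^3$. Its relations therefore have degree at least 9, and its $\operatorname{Tor}_3$ vanishes below degree 11. As $\omega$ has degree 10, it remains nonzero for $M$.

Choose $\xi\in\operatorname{Ext}_A^{2,10}(M,\mathbb F)$ with $\langle\xi,\omega\rangle=1$.

*The class $\xi$ is a permanent cycle in the Adams spectral sequence.* It suffices to show that $\operatorname{Ext}_A^{s,s+7}(M,\mathbb F)=0$ for $s\ge4$. Filter $M$ by degree. The Ext groups of the sphere vanish in filtration $\ge4$ in stems 1 through 5. So only $h_0^s$ on the unique 7-cell can contribute, and it supports a differential because $Sq^1w_2^3=w_2^2w_3$.

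Let $\alpha\in\pi_8^sBSO(3)$ be detected by $\xi$. The class $p_1^2$ reduces to $w_2^4$, so the map $p_1^2:\Sigma^\infty BSO(3)\to\Sigma^8H\mathbb Z$ sends $\xi$ to $h_0^2$. Hence $\langle p_1^2,\alpha\rangle\equiv4\pmod8$, and $\alpha$ has filtration exactly 2.

Extend $BSO(3)\to BO$ to an infinite loop map $QBSO(3)\to BO$. The degree 8 Pontryagin character is a stable class. It takes the value $\pm1$ on a generator of $\pi_8BO$ and restricts to $p_1^2/12$ on $BSO(3)$. So $\alpha$ maps to an odd multiple of the generator. That generator is the octonionic Hopf bundle, which has $w_8\ne0$. Therefore $h(\alpha)\ne0$. The same holds on a sufficiently large finite skeleton. ∎

## 6. Proof of Theorem D

Let $P\to M$ be a free resolution, and let $\xi:P_s\to\Sigma^{s+d}\mathbb F$ be a cocycle. Let $C(k)$ be the largest unstable quotient of $\Sigma^{k+1-s}P$. There are exact sequences of complexes
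$$0\to\Phi C(k+1)\xrightarrow{Sq_0}C(k+1)\to\Sigma C(k)\to0 .$$
The theorem of Lannes and Zarati ([LZ]; see also [KM, §§4.5–4.6]) states that
$$H_iC(k)=\Sigma R_i\Sigma^{k-s+i}M\qquad(k\ge s-i).$$
In this range the long exact sequences break up into the sequences (4), with $\rho$ as connecting map. By definition, $\varphi=\varphi_s^M(\xi)$ is the functional induced by $\xi$ on $H_sC(0)$.

Suppose $\varphi\ne0$, with $s\ge2$ and $d>0$. Let $k$ be maximal such that $\xi$ is nonzero on $H_sC(k)$, and replace $M$ by $\Sigma^kM$. Then $\varphi=\psi\rho$ for an $A$-map $\psi:R_{s-1}M\to\Sigma^m\mathbb F$, and now $d=2m$.

Since $\xi$ kills the $s$-cycles of $C(1)$, it is defined on the $(s-1)$-boundaries. It therefore gives an extension of $H_{s-1}C(1)=\Sigma R_{s-1}M$. The definition of the connecting map says precisely that the functional of this extension satisfies
$$c[Sq^{m+1}|u]=\psi(u)\qquad(u\in R_{s-1}M).\tag{10}$$

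Suppose squares vanish in $M$. By Theorem 2.4, $\psi$ factors through $\rho$, so $m$ is even. Then $\psi(u)=c[Sq^1|u^2]=0$, a contradiction. This proves case 1, and shows that $k=0$ in general.

Now let $s\ge3$. By Theorem 2.4, $\varphi=\psi_1\rho^l$ with $l\ge2$. Here $\psi_1$ is defined on $R_pM$ with $p=s-l$, and we may arrange that $\psi_1(y)=1$ for some $y\in e_pR_pM$. Put $n=|y|$, so that $d=2^ln$.

**Claim.** $y^{2^l}\notin Sq^1R_pM$.

Represent $y$ by a cycle $b_0\in C(l)_p$. We choose $b_j\in C(l)_{p+j}$, for $j\le l$, with
$$\partial b_{j+1}=Sq^{2^jn+1}b_j.\tag{11}$$
Inductively, $b_j$ maps to a cycle of degree $2^jn+1$ in $C(l-j)$, representing some $y_j\in R_{p+j}M$. The right side of (11) is a cycle, because $Sq^{2a+1}Sq^{a+1}=0$. Its class in $H_{p+j}C(l-j)=\Sigma R_{p+j}M$ is a square, hence zero. Since $H_{p+j}C(l)$ injects into this group, $b_{j+1}$ exists. Moreover $\rho y_{j+1}=\Phi y_j$. Thus $\xi(b_l)=\psi_1(y)=1$.

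Put $g_j=Sq^{2^{l-1}n}\cdots Sq^{2^jn}b_j$ for $j<l$, and $g_l=b_l$. The relation $Sq^{2a}Sq^{a+1}=Sq^{2a+1}Sq^a$ gives $\partial g_{j+1}=Sq^1g_j$. The cycle $g_0$ represents $y^{2^l}$.

Whenever $g_j=Sq^1a+\partial a'$, we can replace $g_{j+1}$ by the cycle $g_{j+1}+Sq^1a'$. This preserves the later equations and the value $\xi(g_l)$. If the claim fails, we can do this for $j=0$.

For $j=1,\dots,l-1$ in turn, pass to $C(l-j+1)$. There $g_j$ represents a $Sq^1$-cycle of even degree $d$ in $eR_{p+j}M$. This module is a retract of one of the form $R^+L$, so by (3) the class is a $Sq^1$-boundary, and we can continue. Finally $g_l$ becomes a cycle in $C(1)$ with $\xi(g_l)=1$. This contradicts $k=0$ and proves the claim.

By the claim and (5), $p=0$ and $y^{2^s}\notin Sq^1M$. Put $v=St_{s-3}y$ and $u=St_2v$, so that $\psi(u)=1$.

Suppose $|v|$ is even. Then $8\mid m$, and $Sq^1u=Sq^2u=0$ by (6). As in §4,
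$$[Sq^{m+1}|u]=[Sq^4|Sq_3u]=[Sq^4|e_2^3St_2(Sq_3v)].$$
By Lemma 2.5 this is zero in $T(R_2R_{s-3}M)$. The maps $\tau$ retract $R_2R_{s-3}M$ onto $R_{s-1}M$, so this contradicts (10).

Hence $|v|$ is odd, which forces $s=3$ and $n$ odd. This proves case 3. If $M=\tilde H^*X$, then $y^8=Sq^1(y^6Sq^{n-1}y)$, contradicting the claim. This proves case 2.

Finally, let $M=F(1)/F(1)^{>8}$, with basis $y,y^2,y^4,y^8$. The Ext groups of the sphere vanish in filtration 4 in stems 3, 5 and 6. So $h_0^3$ on the submodule $\mathbb Fy^8$ extends to a class $\xi\in\operatorname{Ext}_A^{3,11}(M,\mathbb F)$. Choose $b_0,\dots,b_3$ satisfying (11) in $P$ itself, with $b_0$ lifting $y$. The elements $g_j$ define a chain map from the minimal resolution of $\Sigma^8A/ASq^1$ to $P$, covering $1\mapsto y^8$. Therefore $\varphi_3^M(\xi)(y_3)=\xi(b_3)=1$. ∎
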